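# Zeros of Eisenstein series have few Galois orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gekeler conjectured that the polynomial $\varphi_k$ whose roots are the $j$-invariants of the non-elliptic zeros of $E_k$ is irreducible, with full symmetric Galois group. We prove that, in every weight, $\varphi_k$ has $O((\log k)^{6+\varepsilon})$ irreducible factors. The same bound holds for every Eisenstein series on a fixed congruence group with coefficients in a number field of bounded degree. For all large $k$, the Galois group of $\varphi_k$ involves an alternating group of degree at least $k^{1/4-\varepsilon}$. The main tool is a $p$-adic analogue of the Rankin–Swinnerton-Dyer theorem: the zeros cluster on the circles where the Hasse invariant has valuation $p/(p+1)$.

## 1. Introduction

For even $k\ge4$, let $E_k$ be the Eisenstein series of level one, and put
$$\varphi_k(T)=\prod (T-j(\tau)),$$
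the product being over the $\mathrm{SL}_2(\mathbb Z)$-classes of zeros of $E_k$ with $j(\tau)\neq0,1728$. This polynomial has rational coefficients and degree $k/12+O(1)$. By Rankin and Swinnerton-Dyer [RSD], its roots are simple and come from points of the unit circle.

Carrillo Santana, Cornelissen and Ringeling [CCR] showed that on any congruence group the zeros of a natural spanning set of Eisenstein series cluster on finitely many geodesics. Their Problem 7 asks about the arithmetic of the corresponding polynomials, and in particular about their Galois groups. In level one the expected answer is the following.

**Conjecture** (Gekeler [Ge]). *The polynomial $\varphi_k$ is irreducible over $\mathbb Q$, and its Galois group is the full symmetric group.*

### Previous results

Gekeler checked irreducibility for $k\le446$. González [Go] proved it for $k=12\cdot2^n$ using a $2$-adic Newton polygon. Chiriac and Jorza [CJ] sharpened his estimates and treated some related forms, again in weights $12\cdot 2^n$. I know of no earlier bound $o(k)$ for the number of irreducible factors that holds in all weights. Nor do I know of a proof that the Galois group is non-solvable for infinitely many $k$.

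The analogous conjectures for Legendre and Kaneko–Zagier polynomials were recently proved by Deng [De] and Nguyen-Dang [ND]. Their method needs orthogonality and a hypergeometric differential equation, which are not available for $\varphi_k$.

### New results

**Theorem A.** *Let $\Gamma\le \mathrm{SL}_2(\mathbb Z)$ be a congruence subgroup, $K\subset\mathbb C$ a number field, and $\varepsilon>0$. Let $f\neq0$ be any element of the Eisenstein space of weight $k\ge3$ for $\Gamma$, with Fourier coefficients in $K$. Then $\{j(\tau):f(\tau)=0\}$ is a union of at most*
$$C\,(\log k)^{6+\varepsilon}$$
*orbits of $\mathrm{Gal}(\overline K/K)$, where $C$ depends only on $\Gamma$, $[K:\mathbb Q]$ and $\varepsilon$.*

*In particular, $\varphi_k$ has $O_\varepsilon((\log k)^{6+\varepsilon})$ irreducible factors over $\mathbb Q$, and all but $o(k)$ of its roots have degree at least $k/(\log k)^7$.*

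The norm forms $\mathcal N_{\Gamma,k}$ of [CCR] are, up to scalars, products of boundedly many Eisenstein series over a fixed cyclotomic field. The bound therefore applies to them too.

**Theorem B.** *For every $\varepsilon>0$ and all sufficiently large even $k$, the group $\mathrm{Gal}(\varphi_k/\mathbb Q)$ has a subquotient $A_n$ with $n\ge k^{1/4-\varepsilon}$. In particular, $\varphi_k$ is solvable by radicals for only finitely many $k$.*

These theorems do not prove Gekeler's conjecture itself, which remains open.

Both rest on locating the zeros $p$-adically. Fix a valuation $v$ above $p$, with $v(p)=1$. If a point $z$ of a modular curve has supersingular reduction, let $h(z)\in(0,1]$ be the valuation of a lift of the Hasse invariant at $z$, truncated at $1$. Otherwise put $h(z)=0$. Sums over zeros always count multiplicity.

**Theorem C.** *Let $N\ge5$ and $p\nmid N$. Let $f\ne0$ be an Eisenstein series of weight $k\geq 3$ on $\Gamma_1(N)$ with algebraic coefficients. Suppose that $f$ is a $T_p$-eigenform, which is automatic if $p\equiv1\pmod N$. Then*
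$$\sum_{z\in X_1(N),\ f(z)=0}\Big|h(z)-\frac p{p+1}\Big|\ \ll_N\ p^2\big(1+v(k(k-1))\big)+p\log k .$$
*For fixed $p,N$ and $k\to\infty$, the zeros equidistribute on the Berkovich curve. The limit is the uniform measure on the Gauss points of the finitely many discs $\{h\ge p/(p+1)\}$.*

The sum has $\asymp_N k$ terms, but it is $O(\log k)$ for fixed $p$ and $N$. For example, for fixed $\eta>0$, all but $O_\eta(\log k)$ roots $\alpha$ of $\varphi_k$ satisfy
$$|v_2(\alpha)-8|<\eta,\qquad |v_3(\alpha-1728)-\tfrac92|<\eta,\qquad |v_5(\alpha)-\tfrac52|<\eta .$$

### Method

The Hecke relation and convexity control the zeros with $h<p/(p+1)$. This half is related to Katz's divisibility theorem for Bernoulli–Hurwitz numbers [K2] and to the overconvergence estimates in [KR].

The harder half is to control the zeros with $h>p/(p+1)$. For this we use Wronskians of the $p+1$ Hecke translates of $f$, in the spirit of Cartan's second main theorem. We compute the size of one such Wronskian at the cusp and carry this information into the supersingular discs.

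The denominator $p+1$ then forces most Galois orbits to have size divisible by the large prime factors of $p+1$. Varying $p$, as in Coleman's treatment of truncated exponentials [Co], gives Theorem A.

## 2. Modular curves at $p$

Fix $N\ge5$ and a prime $p\nmid N$. Put
$$\sigma=\frac1{p+1},\qquad \rho=\frac p{p+1},\qquad \kappa=\frac{k}{p-1}.$$
Let $\mathcal O_0=W(\overline{\mathbb F}_p)$ and $L_0=\mathcal O_0[1/p]$. Let $L$ be a finite extension of $L_0$, with ring of integers $\mathcal O$. A "point" is an $\overline L$-point. The standard facts used in this section can be found in [DR], [K1] and [Gr].

Let $X=X_1(N)$, in the model over $\mathbb Z[1/N]$ classifying pairs $(E,\mu_N\hookrightarrow E)$. It is smooth and projective, with geometrically connected fibres. Modular forms of weight $k$ are sections of $\omega^k$, and their rationality and integrality can be read from the $q$-expansion at $\infty$. We use the Kodaira–Spencer isomorphism $\omega^2\cong\Omega^1(\text{cusps})$.

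The Hasse invariant has simple zeros, so there are $S=(p-1)\deg\omega$ supersingular points modulo $p$. A nonzero form of weight $k$ has $\kappa S$ zeros.

### Discs

At a supersingular point $s$, the completed local ring is $\mathcal O_0[[u]]$, and we trivialize $\omega$ over it. On the residue disc of $s$ we have $h=\min(1,v(u))$. For $0\neq g=\sum b_iu^i\in\mathcal O[[u]][1/p]$ and $r\ge0$, put
$$v_r(g)=v_{s,r}(g)=\min_i\,(v(b_i)+ir).$$
This function is continuous and concave in $r$. For rational $r>0$, it is the minimum of $v(g(P))$ on the circle $v(u(P))=r$. Weierstrass preparation gives
$$v_r(g)=v_0(g)+\sum_{g(z)=0}\min\big(r,v(u(z))\big).\tag{2.1}$$

### Annuli

Let $X_0$ be the Deligne–Rapoport model of level $\Gamma_1(N)\cap\Gamma_0(p)$. Let $\pi_1,\pi_2:X_0\to X$ give the source and target of the universal $p$-isogeny $\Psi$. The map $\pi_1$ is finite flat of degree $p+1$. In characteristic zero it is étale away from the cusps.

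The special fibre of $X_0$ consists of two smooth curves $X^\mu$ and $X^{\rm et}$, crossing at one point above each supersingular $s$.

- On $X^\mu$, the isogeny is Frobenius, $\pi_1$ is an isomorphism, and $\pi_2$ is purely inseparable of degree $p$.
- On $X^{\rm et}$, the isogeny is generically étale, and the roles of $\pi_1$ and $\pi_2$ are exchanged.

The completed local ring above $s$ is $R_0=\mathcal O_0[[x,y]]/(xy-p)$, with $X^\mu=\{x=0\}$. The map $\pi_2$ sends this crossing point to a supersingular point $s'$, with parameter $u'$. The map $s\mapsto s'$ is a bijection.

**Lemma 2.1.** *There are units $e_1,\dots,e_6\in R_0$ such that*
$$u=e_1y+e_2x^p,\qquad u'=e_3x+e_4y^p,\qquad x\frac{du}{dx}=e_5y,$$
*and $\Psi^*:\pi_2^*\omega\to\pi_1^*\omega$ is multiplication by $e_6x$.*

*Proof.* Modulo $y$, the element $u$ is a power series in $x^p$ of order $p$. Modulo $x$, it is a uniformizer of $\overline{\mathbb F}_p[[y]]$. This gives the first formula, and the second follows by symmetry.

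The derivation $x\,d/dx=x\partial_x-y\partial_y$ of $R_0$ kills $u$ modulo $y$. Modulo $x$, it sends $u$ to a unit times $y$. This gives the third formula.

Finally, composing with the dual isogeny shows that $\Psi^*$ divides $p=xy$ in the factorial ring $R_0$. It vanishes on $x=0$ but not on $y=0$. ∎

Let $R=R_0\otimes_{\mathcal O_0}\mathcal O$. An element $G\in R[1/p]$ is a Laurent series $\sum_{i\in\mathbb Z} b_ix^i$ on the annulus $0<v(x)<1$. For $G\ne0$ and $0\le t\le1$, put
$$w_t(G)=w_{s,t}(G)=\min_i\,(v(b_i)+it).$$
This function is continuous and concave in $t$. For rational $t\in(0,1)$, it is the minimum of $v(G)$ on the circle $v(x)=t$. If $G$ has no zero on that circle, then $v(G)$ is constant there.

Let $P$ be a point of the disc, with $r=v(u(P))$. Write $P_0,\dots,P_p$ for its preimages under $\pi_1$, and put $t_i=v(x(P_i))$. By Lemma 2.1,
$$w_t(u-u(P))=\min(pt,\,r,\,1-t).$$
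The changes of slope of this function give the familiar Katz–Lubin description:
$$\begin{cases}t_0=1-r,\quad t_1=\dots=t_p=r/p&\text{if }r<\rho,\\ t_0=\dots=t_p=\sigma&\text{if }r\ge\rho.\end{cases}\tag{2.2}$$
In both cases $\sum t_i=1$. If $r>\sigma$, then every $t_i$ is less than $\rho$. Also, $v(u')=v(x)$ wherever $v(x)<\rho$.

We shall use the derivation
$$D=p\frac d{du}=e_5^{-1}x\cdot x\frac d{dx}.\tag{2.3}$$
It satisfies $w_t(DG)\ge w_t(G)$ for every $t$.

**Lemma 2.2.** *Let $G\neq0$ be a holomorphic modular form of weight $l$ on $X_{0,L}$. Let $B$ be the least valuation of a coefficient of its expansion at the cusp $(\mathrm{Tate}(q),\mu_N,\mu_p)$. Then there are integers $m_s$ such that*
$$w_{s,t}(G)\le B+m_s(1-t)\quad(0\le t\le1),\qquad \frac1S\sum_sm_s\le\frac l{p-1}.$$

*Proof.* This cusp reduces to $X^\mu$. Hence $B$ is the valuation of $G$ along $X^\mu$, which equals $w_{s,1}(G)$ for every $s$. Rescale $G$ so that $B=0$.

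Now $G$ reduces to a nonzero rational section of $\omega^l$ on $X^\mu\cong X_{\overline{\mathbb F}_p}$, regular away from the supersingular points. Let $m_s$ be its order at $s$. Then $\sum m_s\le l\deg\omega$. The expansion of $G$ in powers of $y=p/x$ contains $y^{m_s}$ with a unit coefficient, so $w_{s,t}(G)\le m_s(1-t)$. ∎

## 3. The zeros of a $T_p$-eigenform

This section applies to cusp forms as well as to Eisenstein series. Let $f=\sum_{n\ge0} a_nq^n$ be a form of weight $k\ge2$ on $X_L$, normalized by $\min_n v(a_n)=0$. Suppose that $T_pf=af$ with $a\ne0$. Put
$$\lambda=1+v(a)\ge1,\qquad \beta=\sum_{b\bmod p}\ \min_{n\equiv b\ (p)}v(a_n),$$
and assume that $\beta<\infty$.

The reduction of $f$ is nonzero, so $v_{s,0}(f)=0$ for every $s$. Thus
$$\delta_s(r)=\kappa r-v_{s,r}(f)$$
is convex and vanishes at $0$. Write $c_+=\max(c,0)$. Since $f$ has $\kappa S$ zeros, (2.1) gives
$$\sum_s\delta_s(\rho)=\sum_{f(z)=0}(\rho-h(z))_+\ \ge0.\tag{3.1}$$

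**Theorem 3.1.** *Put $\Lambda=p+\beta+\lambda+\log k$.*

1. *For every $s$, we have $\delta_s(\rho)\le\lambda p/(p-1)\le 2\lambda$.*
2. *For every $s$, choose $c_s\in\overline L$ with $v(c_s)\ge\rho$. Then*
$$\sum_s\ \sum_{\substack{f(z)=0\\ z\text{ in the disc of }s}}\Big(\min\big(1,v(u(z)-c_s)\big)-\rho\Big)_+\ll S\Lambda .$$

*Consequently $\sum_{f(z)=0}|h(z)-\rho|\ll S\Lambda$. The implied constants are absolute.*

The last assertion follows from part 1, formula (3.1), and part 2 with all $c_s=0$. We prove the two parts in five steps.

### Step 1. The Hecke relation

Let $F=\Psi^*\pi_2^*f$, a form of weight $k$ on $X_0$. Locally on $X$, away from the cusps, it has $p+1$ branches $F_0,\dots,F_p$. Classically these are $p^k(\langle p\rangle f)(p\tau)$ and the functions $f((\tau+i)/p)$. Therefore
$$F_0+\dots+F_p=pT_pf=paf.\tag{3.2}$$
On the annulus above $s$, Lemma 2.1 gives
$$F=(e_6x)^kf(u').\tag{3.3}$$

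Let $\Delta=\max_s\delta_s(\rho)$. At a point $Q$ with $v(x(Q))=t<\rho$, convexity gives
$$v(F(Q))\ge kt+\kappa t-\delta_{s'}(t)\ge(p\kappa-\Delta/\rho)\,t.\tag{3.4}$$
Apply (3.2) on the circle $v(u)=\rho$, above which all $t_i$ equal $\sigma$. We obtain
$$\lambda+v_{s,\rho}(f)\ge\kappa\rho-\Delta/p$$
for every $s$. Hence $\Delta\le\lambda+\Delta/p$, which proves part 1.

Put $\mu=p\kappa-3\lambda$. Since $\rho\ge2/3$, it follows from (3.4) and (2.3) that
$$w_t(D^iF)\ge\mu t\qquad(0<t<\rho,\ i\ge0).\tag{3.5}$$

### Step 2. Two Wronskians

The Wronskian of $n$ local sections of $\omega^k$ is a section of
$$\omega^{nk}\otimes(\Omega^1)^{\otimes\binom n2}=\omega^{n(k+n-1)}$$
away from the cusps. We multiply it by $p^{\binom n2}$ and call the result $\mathrm{Wr}$. On $q$-expansions it is the Wronskian for the derivation $pq\,d/dq$. Over a supersingular disc it is $\det(D^ig_j)$, up to a unit of $\mathcal O_0[[u]]$. Such units do not affect valuations, so in local computations we use $\det(D^ig_j)$ itself. Put
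$$\mathcal W=\mathrm{Wr}(F_0,\dots,F_p),\qquad Y_i=\mathrm{Wr}(F_j:j\neq i).$$

Permuting the arguments of a Wronskian changes only its sign. Thus $\mathcal W^2$ is a modular form on $X_L$. Likewise, the $Y_i^2$ are the branches of a modular form $Y^2$ on $X_{0,L}$, of weight $2p(k+p-1)$, with $Y^2(P_i)=Y_i(P)^2$. Both forms are holomorphic at the cusps, because $q\,d/dq$ preserves holomorphy there. We write $v_r(\mathcal W)=\frac12v_r(\mathcal W^2)$ and $w_t(Y)=\frac12w_t(Y^2)$.

Suppose that $v(u(P))>\sigma$ and $I\subseteq\{0,\dots,p\}$. Expanding the determinant and using (3.5) gives
$$v\big(\mathrm{Wr}(F_j:j\in I)(P)\big)\ge\mu\sum_{j\in I}t_j.\tag{3.6}$$
By (2.2) and continuity, it follows that
$$v_{s,r}(\mathcal W)\ge\mu\qquad(r\ge\sigma),\tag{3.7}$$
$$\gamma_s(t):=w_{s,t}(Y)-\mu(1-t)\ge0\qquad(\sigma/p\le t\le\rho).\tag{3.8}$$

### Step 3. The bound for $Y$ is nearly sharp

Let $f_b=\sum_{n\equiv b\ (p)}a_nq^{n/p}$, and let $\zeta$ be a primitive $p$-th root of unity. At the cusp of Lemma 2.2, $Y$ is the Wronskian of the $p$ series $\sum_b\zeta^{ib}f_b$. Hence
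$$Y=\pm\det(\zeta^{ib})\cdot\det\big((pq\,d/dq)^if_b\big),\qquad 0\le i,b<p.$$
The square of the first determinant is $\pm p^p$.

In the second determinant, divide each $f_b$ by a coefficient of least valuation, and let $\overline f_b\neq0$ be the reduction of the result. The determinant then reduces to $\det(b^i)\prod_b\overline f_b$, which is nonzero by Vandermonde's formula. So $Y\ne0$, and the least valuation of its coefficients is $B=p/2+\beta$.

Apply Lemma 2.2 to $Y^2$. We obtain half-integers $m_s$, with average at most $p\kappa+p$, such that
$$\gamma_s(t)\le B+(m_s-\mu)(1-t).$$
The right side is affine in $t$. It is nonnegative at $t=1$, and by (3.8) also at $t=\sigma/p$. Between these two points it is therefore at most the sum of its values there. Put
$$H_s=\max_{\sigma/p\le t\le\rho}\gamma_s(t)\ge0.$$
Then $H_s\le2B+(m_s-\mu)(1-\sigma/p)$, and so
$$\frac1S\sum_sH_s\le2p+2\beta+3\lambda.\tag{3.9}$$

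### Step 4. The bound for $\mathcal W$ is nearly sharp on one circle

**Claim.** *If $\mu>12H_s$, there is an $r\in(1/2,2/3)$ such that*
$$v_{s,r}(\mathcal W)\le\mu+M_s,\qquad M_s:=2H_s+1+\log_2(10pk).$$

We drop the index $s$. Choose an open interval $J\subset(1/2,2/3)$ such that, for $r\in J$, the function $Y^2$ has no zero on the circles $v(x)=1-r$ and $v(x)=r/p$. By (2.2), the function
$$Z=(Y^2)^{p+1}\big/\mathrm{Norm}_{\pi_1}(Y^2)$$
is analytic and invertible on the annulus $1-v(x)\in J$. On the circle $v(x)=1-r$, its valuation is
$$2p\big(w_{1-r}(Y)-w_{r/p}(Y)\big)=2p\Big(\mu\big(1+\tfrac1p\big)r-\mu+\gamma(1-r)-\gamma(r/p)\Big).$$
This is an affine function of $r\in J$. Let $n$ be its slope.

The function $\gamma$ is concave on $[\sigma/p,\rho]$, with values in $[0,H]$. The point $1-r$ is at distance at least $1/6$ from the endpoints of this interval, and $r/p$ is at distance at least $1/(6p)$. Hence $|\gamma'(1-r)|\le6H$ and $|\gamma'(r/p)|\le6pH$. Since $12H<\mu\le2k$, we get
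$$0<n\le10pk.$$

An invertible function on an annulus has a dominant monomial. Thus $n$ is an integer, and $Z=cx^{-n}(1+g)$ with $|g|<1$. The Laurent series
$$\frac xZ\frac{dZ}{dx}=-n+x\frac d{dx}\log(1+g)$$
has constant term $-n$. Fix a rational $r\in J$. There is then a point $P_0$, with $v(x(P_0))=1-r$, at which this series has valuation at most $v(n)$. By (2.3),
$$v\big((DZ/Z)(P_0)\big)\le v(n)+1.$$

Let $P=\pi_1(P_0)$, so that $v(u(P))=r$. In terms of the branches near $P$,
$$\frac{DZ}Z=2\sum_{i=1}^p\Big(\frac{DY_0}{Y_0}-\frac{DY_i}{Y_i}\Big).$$
For some $i$, the $i$-th summand therefore has valuation at most $v(n)+1$ at $P$.

Jacobi's identity for Wronskians states that, for a tuple $\mathbf g$ and two further functions $g_1,g_2$,
$$\mathrm{Wr}\big(\mathrm{Wr}(\mathbf g,g_1),\mathrm{Wr}(\mathbf g,g_2)\big)=\mathrm{Wr}(\mathbf g)\,\mathrm{Wr}(\mathbf g,g_1,g_2).$$
In our situation it gives
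$$\frac{DY_0}{Y_0}-\frac{DY_i}{Y_i}=\pm\frac{\mathcal W\cdot\mathrm{Wr}(F_j:j\ne0,i)}{Y_0Y_i}.$$
By the choice of $J$, we have $v(Y_j(P))=w_{t_j}(Y)\le\mu(1-t_j)+H$ for every $j$. Together with (3.6), this yields
$$\begin{aligned}v(\mathcal W(P))&\le v(n)+1+2H+\mu(1-t_0)+\mu(1-t_i)-\mu(1-t_0-t_i)\\&=\mu+2H+1+v(n).\end{aligned}$$
Since $v(n)\le\log_2 n$, the claim follows.

### Step 5. Passing to the inner discs

Fix $s$. Let $v'_r$ be defined like $v_r$, with $u-c_s$ in place of $u$. It is concave in $r$, and $v'_r=v_r$ for $r\le\rho$. By (2.1), the contribution of $s$ to the sum in part 2 is
$$I_s=v'_1(f)-v_\rho(f).$$

*Suppose first that $\mu>12H_s$.* The concave function $v_r'(\mathcal W)-\mu$ is nonnegative at $r=1/3$ by (3.7). By Step 4, it is at most $M_s$ at some $r\in(1/2,2/3)$. Hence
$$v_1'(\mathcal W)\le\mu+4M_s.$$

On the other hand, (3.2) gives $\mathcal W=pa\,\mathrm{Wr}(f,F_1,\dots,F_p)$. At a point with $v(u-c_s)=1$, all $t_i$ equal $\sigma$. At such a point we also have $v(D^if)\ge v_1'(f)$, since $D=p\,d/du$. By (3.5),
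$$v_1'(\mathcal W)\ge v_1'(f)+\mu\rho.$$
Combining the two bounds gives $v_1'(f)\le\mu\sigma+4M_s\le\kappa\rho+4M_s$. Thus
$$I_s\le\delta_s(\rho)+4M_s\le2\lambda+4M_s.$$

*Suppose next that $\mu\le12H_s$.* Then $\kappa\le12H_s+3\lambda$. Concavity and $v_0(f)=0$ give $v_1'(f)\le v_\rho(f)/\rho$. Therefore
$$I_s\le v_\rho(f)=\kappa\rho-\delta_s(\rho)\le12H_s+3\lambda-\delta_s(\rho).$$

In both cases, using part 1,
$$I_s\le12H_s+4\lambda+4+4\log_2(10pk)-\delta_s(\rho).$$
Sum over $s$, and apply (3.1) and (3.9). This proves Theorem 3.1. ∎

## 4. Proof of Theorem C

Embed the coefficient field of $f$ in $\overline L$, compatibly with $v$. By [DS, Theorems 4.5.1 and 4.5.2], the Eisenstein space of weight $k\ge3$ on $\Gamma_1(N)$ has a basis consisting of the series $E^{\psi,\chi}(t\tau)$. Here $\psi,\chi$ are primitive characters with $\psi\chi(-1)=(-1)^k$, and $t\,\mathrm{cond}(\psi)\,\mathrm{cond}(\chi)$ divides $N$. For $n\ge1$, the $n$-th coefficient of $E^{\psi,\chi}$ is
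$$\sum_{d\mid n}\psi(n/d)\chi(d)d^{k-1}.$$
The constant term is $0$ or $-B_{k,\chi}/2k$. By the von Staudt–Clausen theorem, its valuation is at least $-v(2pk)$.

The $T_p$-eigenvalue of $E^{\psi,\chi}(t\tau)$ is the unit $\psi(p)+\chi(p)p^{k-1}$. Thus $\lambda=1$ for every Eisenstein eigenform, and $T_p$ acts as a scalar when $p\equiv1\pmod N$.

**Lemma 4.1.** *For $f$ as in Theorem C, we have $\beta\ll_Np\,\big(1+v(k(k-1))\big)$.*

*Proof.* Write $f=\sum c_{\psi,\chi,t}E^{\psi,\chi}(t\tau)$. With $\phi$ denoting Euler's function, put
$$\nu_t=\min_{\psi,\chi}v(c_{\psi,\chi,t}),\qquad \nu=\min_t\nu_t,\qquad A=v\big(8p^2(k-1)^2\phi(N)^2\big).$$
Every coefficient of $f$ has valuation at least $\nu-v(2pk)$.

Choose $t$ minimizing $\nu_t+(A+1)t$. Then $\nu_t\le\nu+(A+1)N$, and $\nu_{t'}>\nu_t+A$ for $t'<t$. It suffices to find, in each class $b$ modulo $p$, an $n$ with $v(a_n)\le\nu_t+A$. Since $a_{pn}=a\,a_n$ for $p\nmid n$, and $a$ is a unit, we may assume that $p\nmid b$.

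By orthogonality of characters, there are $d_1,d_2\in(\mathbb Z/N)^\times$ for which
$$A_1=\sum_{\psi,\chi}c_{\psi,\chi,t}\,\chi(d_1)\psi(d_2)$$
has valuation at most $\nu_t+2v(\phi(N))$. For $\xi\in\mathbb Z_p^\times$, put
$$g(\xi)=\sum_{\psi,\chi}c_{\psi,\chi,t}\big(\psi(d_1)+\chi(d_1)\xi^{k-1}\big)\Big(\psi(d_2)+\chi(d_2)\big(\tfrac b{t\xi}\big)^{k-1}\Big).$$
This has the form $A_0+A_1\xi^{k-1}+A_{-1}\xi^{1-k}$. Let $\xi_0=1+2p$ and $\theta=\xi_0^{k-1}$. Then
$$g(\xi_0^2)-(1+\theta^{-1})g(\xi_0)+\theta^{-1}g(1)=A_1(\theta-1)(\theta-\theta^{-1}).$$
We have $v(\theta-1)=v(2p(k-1))$ and $v(\theta^2-1)=v(4p(k-1))$. So some $\xi$ satisfies $v(g(\xi))\le\nu_t+A$.

By Dirichlet's theorem, there are distinct primes $\ell_i\equiv d_i\pmod N$, with $\ell_1$ and $\ell_2$ arbitrarily close $p$-adically to $\xi$ and $b/(t\xi)$ respectively. Put $n=t\ell_1\ell_2$, so that $n\equiv b\pmod p$. Only the terms with $t'\mid t$ contribute to $a_n$. Those with $t'=t$ have a sum arbitrarily close to $g(\xi)$, and the others have valuation greater than $\nu_t+A$. Hence $v(a_n)\le\nu_t+A$. ∎

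Since $S\ll_Np$, Theorem 3.1 and Lemma 4.1 give the inequality in Theorem C.

For equidistribution, fix $p$ and $N$, so that $\Lambda=O(\log k)$. Each supersingular residue disc contains at least $v_{s,\rho}(f)/\rho\ge\kappa-3$ of the $\kappa S$ zeros.

The Gauss point of $\{v(u)\ge\rho\}$ has a basis of neighbourhoods of the form $\{v(u)>\rho-\eta\}$ with finitely many discs $\{v(u-c)\ge\rho+\eta\}$ removed, where $v(c)\ge\rho$. Fix one such neighbourhood for each $s$. By Theorem 3.1, their union contains all but $O(\log k)$ zeros. Each therefore contains a proportion $1/S+o(1)$ of the zeros. This proves Theorem C. ∎

The examples after Theorem C follow by taking $N=5$ or $7$. The standard formulas for $c_4$ and $c_6$ show that, when $0<h<1$, we have $v_2(j)=12h$, $v_3(j-1728)=6h$ and $v_5(j)=3h$ at the respective primes.

## 5. Proof of Theorem A

We use the Bombieri–Vinogradov theorem [IK, Chapter 17]. For fixed $A,\varepsilon>0$, it states that
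$$\sum_{d\le z^{1/2-\varepsilon}}\ \max_{(b,d)=1}\Big|\pi(z;d,b)-\frac{\mathrm{li}(z)}{\phi(d)}\Big|\ll\frac z{(\log z)^A}.\tag{5.1}$$

Choose $M\ge3$ with $\Gamma(M)\subseteq\Gamma$. Then $f(M\tau)$ is an Eisenstein series on $\Gamma_1(N)$, where $N=M^2$. Moreover, $j(M\tau)$ is a function on $X=X_1(N)$ defined over $\mathbb Q$. It therefore suffices to prove the following statement.

**Theorem 5.1.** *Let $f\neq0$ be an Eisenstein series of weight $k\ge3$ on $\Gamma_1(N)$, $N\ge5$, with coefficients in $K$. Its divisor is a sum of $O((\log k)^{6+\varepsilon})$ orbits of $\mathrm{Gal}(\overline K/K)$, counted with multiplicity. The constant depends only on $N$, $[K:\mathbb Q]$ and $\varepsilon$.*

*Proof.* Implied constants may depend on these three quantities. We may assume that $k$ is large.

*One prime.* Let $p\equiv1\pmod N$ be a prime not dividing $k(k-1)$. Let $\ell>[K:\mathbb Q]$ be a prime dividing $p+1$. We claim that
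$$\#\{\text{orbits }O\text{ in }\mathrm{div}f:\ \ell\nmid|O|\}\ll p^2(p+\log k).\tag{5.2}$$

Embed $\overline K$ in $\overline L$. Take $L=KL_0$, and put $e=[L:L_0]\le[K:\mathbb Q]$. The group $\mathrm{Gal}(\overline L/L)$ preserves $O$, each residue disc, and the function $h$. If $O'\subseteq O$ is one of its orbits and $0<h<1$ on $O'$, then
$$\sum_{z\in O'}h(z)=v\Big(\prod_{z\in O'}u(z)\Big)\in\tfrac1e\mathbb Z.$$
On the remaining orbits, $h$ is $0$ or $1$. Hence $e\sum_{z\in O}h(z)$ is an integer.

If $\ell\nmid|O|$, then $e|O|\rho$ lies in $\frac1{p+1}\mathbb Z$ but is not an integer. Consequently
$$\sum_{z\in O}|h(z)-\rho|\ge\frac1{e(p+1)}.$$
Theorem C now gives (5.2).

*Many primes.* Put $T=(\log k)^{1+\varepsilon}$ and $z=T^{2+\varepsilon}$. By (5.1), for all but $o(T/\log T)$ primes $\ell\in(T,2T]$, there are $\gg z/(T\log z)$ primes $p\le z$ with
$$p\equiv1\pmod N,\qquad p\equiv-1\pmod\ell.$$
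Let $\mathcal L$ be the set of these $\ell$, so that $|\mathcal L|\gg T/\log T$.

Only $O(\log k)$ primes divide $k(k-1)$. For each $\ell\in\mathcal L$ we can therefore choose such a $p$ with $p\nmid k(k-1)$. By (5.2), each $\ell\in\mathcal L$ divides the size of all but $O(z^3)$ orbits.

On the other hand, each orbit has size $O(k)$, so its size has $O(\log k)=o(|\mathcal L|)$ prime factors. Each orbit thus has $\ell\nmid|O|$ for at least half of the $\ell\in\mathcal L$. Counting the pairs $(O,\ell)$ with $\ell\nmid|O|$ shows that the number of orbits is
$$O(z^3)=O\big((\log k)^{3(1+\varepsilon)(2+\varepsilon)}\big).$$
Renaming $\varepsilon$ completes the proof. ∎

## 6. Proof of Theorem B

Theorem C does not guarantee that any zero lies exactly on the circle $h=\rho$. We first produce such zeros for many primes $p$.

**Proposition 6.1.** *Let $k$ be even and let $p\ge7$ be prime. Suppose that*
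$$k=m(p-1)+l,\qquad4\le l\le p-3,\qquad p+l+1\le m\le2p.$$
*Then every prime $\ell>12$ dividing $p+1$ divides $|\mathrm{Gal}(\varphi_k/\mathbb Q)|$.*

*Proof.* Take $N=5$. Then $\deg\omega=1$, $S=p-1$, and $j$ has degree $12$ on $X$. Let
$$f=G_k=-\frac{B_k}{2k}+\sum_{n\ge1}\Big(\sum_{d\mid n}d^{k-1}\Big)q^n.$$
By Kummer's congruence, $f$ is $p$-integral and reduces to $\overline G_l$ times the $m$-th power of the Hasse invariant. The form $\overline G_l$ has only $l<S$ zeros, so we can choose $s$ with $\overline G_l(s')\neq0$. Then $f$ has exactly $m$ zeros in the disc of $s'$.

By (2.1) and part 1 of Theorem 3.1, these zeros satisfy
$$\sum(\rho-h(z))_+=\delta_{s'}(\rho)-(\kappa-m)\rho<2.$$
A zero with $0<v(u')\le\sigma$ would have at least $p+1$ conjugates over $L_0$. Together they would contribute at least $(p+1)(\rho-\sigma)=p-1$ to this sum. So no such zero exists.

Weierstrass preparation, Lemma 2.1 and (3.3) now give a constant $c\in\mathcal O_0^\times$ such that
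$$v\Big(\frac F{cx^n}-1\Big)>0\quad\text{on }v(x)=\sigma,\qquad\text{where } n=k+m=mp+l.$$

Choose $\varpi$ with $\varpi^{p+1}=p$, and write $x=\varpi\xi$ and $u=\varpi^pU$. Lemma 2.1 becomes $U=e_1/\xi+e_2\xi^p$. Let $\overline e_1,\overline e_2\in\overline{\mathbb F}_p^\times$ be the residues of the two units. Above a point with $v(U)\ge0$, the $p+1$ values of $\xi$ reduce to the roots $\overline\xi_0,\dots,\overline\xi_p$ of
$$\xi^{p+1}-U_1\xi-V,\qquad U_1=\overline U/\overline e_2,\quad V=-\overline e_1/\overline e_2\neq0.$$
By (3.2), the function $paf/(c\varpi^n)$ is integral on the closed disc $v(U)\ge0$, and its reduction is $\sum_j\overline\xi_j^{\,n}$.

In characteristic $p$,
$$\sum_{d\ge1}\sum_j\overline\xi_j^{\,d}\,T^d=\frac{VT^{p+1}}{1-U_1T^p-VT^{p+1}}.$$
Extracting the coefficient of $T^{mp+l}$ gives
$$\sum_j\overline\xi_j^{\,n}=\sum_{0\le i\le(m-l)/(p+1)}\binom{m-1-i}{l-1+pi}V^{\,l+pi}\,U_1^{\,m-l-(p+1)i}.$$
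By Lucas's theorem and the hypothesis on $m$, the terms $i=0$ and $i=1$ both have nonzero coefficients. This polynomial in $\overline U$ therefore has a nonzero root. Hence $f$ has a zero $z$ with $v(u(z))=\rho$.

It follows that $p+1$ divides $[L_0(z):L_0]$. Since $[L_0(z):L_0(j(z))]\le12$, the prime $\ell$ divides $[L_0(j(z)):L_0]$. In particular $j(z)\ne0,1728$, so $j(z)$ is a root of $\varphi_k$. Finally, $\mathrm{Gal}(\varphi_k/L_0)$ is a subgroup of $\mathrm{Gal}(\varphi_k/\mathbb Q)$. ∎

### Many primes satisfy the hypothesis

Put $M=\sqrt{k/2}$ and $\eta=(\log k)^{-2}$. Call an integer $n\in[M,(1+\eta)M]$ *good* if the fractional part of $k/n$ lies in $[\eta,1-5\eta]$. For good $n$, division with remainder gives $k=mn+l$, with
$$\eta n\le l\le n-5\eta n,\qquad 2n-4\eta n-1\le m\le2n.$$
For large $k$, Proposition 6.1 therefore applies to every prime $p$ with $p-1$ good.

The second derivative of $n\mapsto bk/n$ has size $\asymp b/M$ on this interval. Van der Corput's second derivative estimate [IK, §8.3] gives
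$$\sum_{M\le n\le(1+\eta)M}e^{2\pi ibk/n}\ll(bM)^{1/2}\qquad(b\ge1).$$
By the Erdős–Turán inequality, with frequencies $b\le M^{1/3}$, the number of $n$ that are not good is $O(\eta^2M+M^{2/3})=O(\eta^2M)$.

Fix a small $\varepsilon>0$. Consider the pairs of primes $(p,\ell)$ with
$$p-1\in[M,(1+\eta)M],\qquad M^{1/2-2\varepsilon}\le\ell\le M^{1/2-\varepsilon},\qquad \ell\mid p+1.$$
By (5.1) and Mertens's theorem, there are $\gg_\varepsilon\eta M/\log M$ such pairs. Each $p$ occurs in $O(1)$ pairs, so the same lower bound holds when we require $p-1$ to be good. Each $\ell$ occurs in $O(M^{1/2+2\varepsilon})$ pairs.

Thus, for large $k$, the order of $\mathcal G=\mathrm{Gal}(\varphi_k/\mathbb Q)$ is divisible by at least $M^{1/2-3\varepsilon}$ distinct primes $\ell\ge M^{1/2-2\varepsilon}$.

### Group theory

By Theorem A, $\mathcal G$ has $O((\log k)^7)$ orbits on the roots. A maximal chain of block systems embeds each transitive constituent in an iterated wreath product of at most $\log_2k$ primitive groups. Each of these has degree at most $k$ and is a subquotient of $\mathcal G$.

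Every prime dividing $|\mathcal G|$ divides the order of one of these $O((\log k)^8)$ primitive groups. So one of them, say $\mathcal H$, has order divisible by at least $M^{1/2-4\varepsilon}$ of the primes $\ell$ found above.

By Maróti [Ma, Theorem 1.1], a primitive group $\mathcal H$ of degree $d>1$ satisfies one of the following:

- $A_n^r\le\mathcal H\le S_n\wr S_r$, with $d=\binom ni^r$ for some $i$;
- $\mathcal H$ is one of four Mathieu groups;
- $|\mathcal H|<d^{1+\log_2d}$.

In the last two cases, $|\mathcal H|$ has only $O((\log k)^2)$ prime factors. For large $k$ the first case must therefore hold. Since $r\le\log_2k<\ell$, we have $n\ge\ell\ge M^{1/2-2\varepsilon}$. Thus $A_n$ is a subquotient of $\mathcal G$, and renaming $\varepsilon$ proves Theorem B. ∎
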